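# Localization at the bottom of the spectrum for alloy-type Schrödinger operators with sign-changing potentials and singular disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Anderson localization and strong dynamical localization at the bottom of the spectrum for alloy-type Schrödinger operators on $\mathbb R^d$, $d\ge2$. The single-site potential is any nonzero bounded function of compact support. The coupling constants have any compactly supported law with at least three points in its support. No sign, symmetry, weak-disorder or regularity assumption is made. In this generality "three" cannot be replaced by "two". If the single-site potential has a fixed sign, two points suffice, and the proof improves the polynomial probability bounds of Bourgain–Kenig and Germinet–Klein to superpolynomial ones.

## 1. Introduction

For $x\in\mathbb R^d$, let $|x|$ be the maximum norm. Put $\Lambda_r(y)=y+[-r-\frac12,r+\frac12)^d$, and let $\chi_y$ be the indicator of $\Lambda_0(y)$. We study
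$$H_\omega=-\Delta+V_0+\sum_{k\in\mathbb Z^d}\omega_ku_k,\qquad u_k=u(\cdot-k),$$
on $L^2(\mathbb R^d)$. The potential $V_0$ is real, bounded and $\mathbb Z^d$-periodic. The function $u$ is real, is not a.e. zero, and satisfies $\sum_k\|\chi_ku\|_\infty<\infty$. The $\omega_k$ are i.i.d. with law $\mu$, and the convex hull of $\operatorname{supp}\mu$ is $J=[a,b]$ with $a<b$.

Let $E_0$ be the bottom of the almost sure spectrum, and let $N$ be the integrated density of states. Our only structural hypothesis is:

**(H)** *The support of $\mu$ has at least three points, or $u$ does not change sign.*

### Previous results

When $u$ changes sign, $H_\omega$ is not monotone in $\omega$, and the configurations that minimize the energy are in general unknown. Klopp [K1] and Hislop–Klopp [HK] proved Wegner estimates near $E_0$ for regular densities. Leonhardt, Peyerimhoff, Tautenhahn and Veselić [LPTV] proved them at all energies for lattice models and generalized step functions.

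For bounded couplings in $d\ge2$, localization near $E_0$ was known only for regular $\mu$, and only under a further assumption such as:

- weak disorder [K2, BTV];
- a small negative part of $u$ [V], [LPTV, Theorem 2.8];
- reflection symmetry, with $u$ supported in one cell [KN1, KN2];
- large disorder, on the lattice [Kr, ESS].

Shen [Sh] extended the Lifshitz tails of [KN1, KN2] to some non-symmetric cases in which $E_0$ is explicit. For $d=1$ see [DSS].

For singular $\mu$, $d\ge2$ and $u\ge0$, localization near $E_0$ is due to Bourgain–Kenig [BK] and, for general laws, to [AGKW, GK]. These proofs use monotonicity through Sperner's lemma. They bound the probability of a bad box by $L^{-pd}$ with $p<3/8$. Consequently they control only small fractional powers of transport moments, and give log-Hölder continuity of $N$ of bounded order. The recent lattice theorem [LLZ] also controls only such fractional powers. I know of no earlier localization theorem for sign-changing $u$ and atomic $\mu$ on $\mathbb R^d$, $d\ge2$.

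### New results

Let $H^L_\omega$ be the operator on the torus $\mathbb T=\mathbb R^d/4L\mathbb Z^d$ with couplings $\omega_k$, $k\in[-2L,2L)^d$. Write
$$\pi(L)=\exp\big(-c(\log L)^2/\log\log L\big).$$

**Theorem 1.1.** *Let $d\ge2$, let $u$ have compact support, and assume (H). There are $E_1>E_0$ and $c>0$ such that, with $I=[E_0,E_1]$:*

**(a)** *For all large $L$ and all $E\in I$,*
$$\mathbb P\big(\operatorname{dist}(E,\sigma(H_\omega^L))\le 2e^{-\sqrt L}\big)\le\pi(L).$$

**(b)** *Almost surely, $H_\omega$ has pure point spectrum in $I$, with exponentially decaying eigenfunctions.*

**(c)** *For $x,y\in\mathbb Z^d$ with $|x-y|$ large,*
$$\mathbb E\sup_{|f|\le1}\|\chi_xf(H_\omega)1_I(H_\omega)\chi_y\|_1\le\pi(|x-y|).$$
*In particular, $\mathbb E\sup_t\||x|^qe^{-itH_\omega}1_I(H_\omega)\chi_0\|_{\rm HS}^2<\infty$ for every $q>0$.*

**(d)** *For all small $\varepsilon$ and all $E\in I$, $N(E+\varepsilon)-N(E-\varepsilon)\le\pi(|\log\varepsilon|)$.*

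Parts (a), (c) and (d) improve on [BK, GK] even for the Bernoulli model with $u\geq 0$.

**Theorem 1.2.** *Let $d\ge1$ and assume (H). Then $N(E_0+\delta)\le C\exp(-c|\log\delta|^d)$ for small $\delta>0$.*

**Corollary 1.3.** *Consider the discrete alloy-type model of [LPTV] on $\ell^2(\mathbb Z^d)$, $d\ge1$. Suppose $u\ne0$ decays exponentially and $\mu$ has a compactly supported density of bounded variation. Then the model is exponentially localized near the bottom of its spectrum.*

This removes the hypotheses of positive mean and small negative part from [LPTV, Theorem 2.8].

**Hypothesis (H) cannot be dropped.** Klopp and Nakamura [KN1] give a sign-changing $u$ and a two-point law with $E_0=0$ and $N(\delta)\asymp\delta^{d/2}$. So Theorem 1.2 fails for that model.

Theorem 1.1(c) fails for it too. Each $H_\omega$ there has a zero-energy solution bounded above and below by positive constants, uniformly in $\omega$. Conjugation by it gives a uniformly elliptic operator. The Gaussian lower bound for its heat kernel gives $\|\chi_xe^{-sH_\omega}\chi_0\|\ge c|x|^{-d}$ at $s=|x|^2$, while energies outside $I$ contribute at most $e^{-E_1s}$.

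We do not treat internal band edges, nor localization for singular $\mu$ with non-compactly supported $u$.

### Method

1. A coupling in the interior of $J$ can be moved in either direction without creating spectrum below $E_0$. This forces an energy cost, and we never need to identify a minimizer (Section 2).
2. Sperner's lemma is replaced by an anti-concentration bound for determinants (Section 4 and Lemma 7.2). It only needs some linear combination of the responses of each site to be positive. With three values of the coupling, a second difference provides one.
3. We reveal the couplings by sweeping a hyperplane across the box. Unique continuation shows that a regularized determinant can become small only gradually. A resonance therefore needs about $\log L/\log\log L$ successive coincidences, each of conditional probability at most $L^{-c}$ (Section 7).

Free sites and the use of quantitative unique continuation come from [BK]. The reduction to a determinant is in the spirit of [Bo]. Starting a multiscale analysis from an exponentially weak gap estimate follows [GK, ST].

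### Conventions

Constants $c,C$ depend only on $d,V_0,u,\mu$. We write $\|\cdot\|_\Omega$ for the $L^2(\Omega)$ norm and $\|\cdot\|_{-1}$ for the $H^{-1}(\mathbb R^d)$ norm. Gradients, vector fields and vectors in auxiliary spaces carry the Euclidean norm. For $t\in J^{\mathbb Z^d}$, let $H(t)$ be the operator with couplings $t$.

For fixed $f\in C_c^\infty$, the function $t\mapsto\langle f,H(t)f\rangle$ is continuous and affine. It is therefore minimized on $\{a,b\}^{\mathbb Z^d}\subset\operatorname{supp}\mathbb P$. Hence $H(t)\ge E_0$ for **all** $t\in J^{\mathbb Z^d}$. We normalize $E_0=0$.

After changing the signs of $u$ and $\omega$ if necessary, we are in one of two cases. Fix a small $\eta>0$.

- **Case A:** $\operatorname{supp}\mu$ has at least three points. Put $J_\eta=[a+\eta,b-\eta]$. A triple of numbers is *separated* if its pairwise distances are at least $\eta$.
- **Case B:** $\operatorname{supp}\mu=\{a,b\}$ and $u\ge0$. Put $J_\eta=\{b\}$. A triple is *separated* if it contains both $a$ and $b$.

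We choose $\eta\le\min(1,(b-a)/2)$ so that $\mu(J_\eta)>0$ and three independent samples of $\mu$ are separated with positive probability.

We use two standard bounds, valid on $\mathbb R^d$ and on $\mathbb T$ for $|E|\le1$ (see [Si]):
$$\|\psi\|_{H^1(\Lambda_r(y))}\le C\|(H-E)\psi\|_{\Lambda_{r+1}(y)}+C\|\psi\|_{\Lambda_{r+1}(y)},\tag{1.1}$$
$$\operatorname{Tr}\chi_y1_{(-\infty,2]}(H)\chi_y\le C.\tag{1.2}$$

## 2. The energy cost of interior couplings

Tile $\mathbb R^d$ by a periodic grid of cubes of integer side $R$, each a union of unit cells. A tile is *soft* for $t$ if it contains a site $k$ at distance at least $R/4$ from its boundary with $t_k\in J_\eta$. For large $R$, with $q=1-\mu(J_\eta)<1$,
$$\mathbb P(\text{a given tile is not soft})\le q^{(R/4)^d}.\tag{2.1}$$

**Proposition 2.1.** *There are $R_0$ and $C_0$, independent of $\eta$, such that for all $R\ge R_0$ and all $t$,*
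$$H(t)\ge\eta^2e^{-C_0R}\,1_{\rm soft},$$
*where $1_{\rm soft}$ is the indicator of the union of the soft tiles.*

*Proof.* Choose one site as above in each soft tile, and call the resulting set $S$. In Case B, lower $t_k$ to $(a+b)/2$ for $k\in S$; this only lowers the operator. In both cases $t^\pm=t\pm\eta1_S$ now belongs to $J^{\mathbb Z^d}$, so $H(t^\pm)\ge0$.

By the Allegretto–Piepenbrink theorem [Si], there are positive solutions of $H(t^\pm)\varphi_\pm=0$. Put $Y_\pm=\nabla\log\varphi_\pm$. Harnack's inequality and interior gradient estimates give $|Y_\pm|\le C$. The potential of $H(t^\pm)$ equals $\operatorname{div}Y_\pm+|Y_\pm|^2$, so
$$\langle f,H(t^\pm)f\rangle=\|\nabla f-Y_\pm f\|^2 .$$

We average these two identities, as in the supersolution construction of Hardy weights [DFP]. Put $g=\frac12\log(\varphi_+\varphi_-)$, $w=\frac12(Y_+-Y_-)$ and $f=e^gh$. Then
$$\langle f,H(t)f\rangle=\int e^{2g}\big(|\nabla h|^2+|w|^2|h|^2\big),\qquad \operatorname{div}w+2\nabla g\cdot w=\eta\sum_{k\in S}u_k .\tag{2.2}$$

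Fix $\phi\in C_c^\infty$ with $\int u\phi=2$. Take $R_0$ so large that $\operatorname{supp}\phi\subset\{|x|<R_0/4\}$ and $\sum_{|k|\ge R_0/2}|\int u_k\phi|\le1$. Let $T$ be a soft tile and $k\in S\cap T$. Testing the second identity in (2.2) against $\phi(\cdot-k)$ gives $\|w\|_T\ge c\eta$.

Let $\bar h$ be the mean of $h$ on $T$. Since $|w|\le C$,
$$c\eta^2|\bar h|^2\le2\int_T|w|^2|h|^2+C\int_T|h-\bar h|^2 .$$
With Poincaré's inequality, this gives
$$\int_T|h|^2\le C\eta^{-2}R^{d+2}\int_T\big(|\nabla h|^2+|w|^2|h|^2\big).$$
The oscillation of $g$ on $T$ is at most $CR$. Insert the weight $e^{2g}$ and sum over the soft tiles. ∎

*Proof of Theorem 1.2.* Choose $R\asymp|\log\delta|$ with $\eta^2e^{-C_0R}\ge2\delta$. Let $P=1_{[0,\delta]}(H_\omega)$, and let $\mathcal T$ be the expected trace per unit volume for $R\mathbb Z^d$-covariant operators. Proposition 2.1 gives $P1_{\rm soft}P\le P/2$. By cyclicity of $\mathcal T$, (1.2) and (2.1),
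$$N(\delta)=\mathcal T(P)\le2\mathcal T\big((1-1_{\rm soft})P(1-1_{\rm soft})\big)\le Cq^{(R/4)^d}.\qquad∎$$

*Proof of Corollary 1.3.* We first check Proposition 2.1 for the bounded lattice operator $h(t)\geq0$. Let $W=\sum_{k\in S}u_k$. From $h(t)\pm\eta W\ge0$ we get
$$\eta|\langle g,Wf\rangle|\le\langle g,h(t)g\rangle^{1/2}\langle f,h(t)f\rangle^{1/2},$$
and hence $\eta^2\|Wf\|^2\le C\langle f,h(t)f\rangle$. If $u(x_*)\ne0$ and $R$ is large, then $|W(k+x_*)|\ge c$ for $k\in S$.

A positive solution $\varphi$ of $h(t)\varphi=0$ has bounded ratios at neighbouring sites, and
$$\langle f,h(t)f\rangle=\sum_{\text{edges }xy}\varphi(x)\varphi(y)\,|(f/\varphi)(x)-(f/\varphi)(y)|^2.$$
Joining each point of a soft tile to $k+x_*$ by a path of length at most $dR$ inside the tile proves the proposition.

Now fix $\xi,\zeta>0$. Take $R=\lfloor\epsilon\log l\rfloor$ with $C_0\epsilon\le\zeta/4$. Since $\mu$ has no atoms, $q\to0$ as $\eta\to0$. So for small fixed $\eta$ and large $l$, all tiles meeting $\Lambda_l(0)$ are soft with probability at least $1-l^{-\xi}$. On that event the restriction of $h_\omega$ to $\Lambda_l(0)$ is at least $2l^{-\zeta/2}$, whatever the couplings outside $\Lambda_{4l}(0)$ are.

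By the Combes–Thomas estimate, the Green function from the centre to the boundary is then at most $\exp(-l^{1-\zeta})$ for all $|E|\le l^{-\zeta/2}$. For $\xi>2d$, small $\zeta$ and large $l$, this gives the uniform initial scale estimate of [LPTV, Definition 7.6] with $m_0=l^{-\zeta}$. By [LPTV, Theorem 2.6], that estimate implies exponential localization in the same interval. ∎

From now on $d\ge2$ and $\operatorname{supp}u\subset\Lambda_{r_u}(0)$ for an integer $r_u$. Put $B_k=\Lambda_{r_u}(k)$ and $B_k^+=\Lambda_{r_u+1}(k)$.

## 3. Unique continuation from $u\psi$

We use two published results. Balls are Euclidean.

**Logunov–Malinnikova** [LM, Theorem 2.1]. Suppose $\operatorname{div}(\mathsf a\nabla v)=0$ in $B(x_0,2\rho_0)$, with $\mathsf a$ uniformly elliptic and Lipschitz. Let $F\subset B(x_0,\rho_0)$ have positive measure. Then
$$\sup_{B(x_0,\rho_0)}|v|\le C\Big(\sup_F|v|\Big)^\alpha\Big(\sup_{B(x_0,2\rho_0)}|v|\Big)^{1-\alpha}.$$
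Here $C$ and $\alpha\in(0,1)$ depend only on $d,\rho_0,|F|$ and the ellipticity and Lipschitz constants.

**Bourgain–Klein** [BKl], in the form of [Kle, Theorem 2.1]. Let $V$ be real and bounded, and let $\psi\in H^2(\Omega)$ be real. Let $\Theta\subset\Omega$ be bounded and measurable with $\|\psi\|_\Theta>0$. Suppose $Q=\sup_{y\in\Theta}|y-x_0|_2\ge1$, $B(x_0,6Q+2)\subset\Omega$, and $0<\rho_0\le\min(\operatorname{dist}(x_0,\Theta),\frac12)$. Then
$$(\rho_0/Q)^{C(Q^{4/3}+\log(\|\psi\|_\Omega/\|\psi\|_\Theta))}\|\psi\|_\Theta^2\le\|\psi\|^2_{B(x_0,\rho_0)}+\rho_0^2\|(-\Delta+V)\psi\|_\Omega^2,$$
where $C$ depends only on $d$ and a bound for $\|V\|_\infty$.

**Lemma 3.1.** *Let $A=-\Delta+V$ with $V$ real and $\|V\|_\infty\le C$. Let $r$ be large and $\Omega=B(0,20dr)$. Suppose $\psi\in H^2(\Omega)$ satisfies*
$$\|\psi\|_\Omega\le1,\qquad A\psi=0\ \text{on }\Lambda_{r_u+2}(0),\qquad\|u\psi\|_{-1}+\|A\psi\|_\Omega\le s.$$
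*Then $\|\psi\|_{\Lambda_{2r}(0)}\le e^{2r^{4/3}}s^{c/\log r}$.*

*Proof.* We may assume that $s\le1$ and, treating real and imaginary parts separately, that $\psi$ is real. Elliptic regularity gives $\|\psi\|_{C^1(B_0^+)}\le C$.

Fix a smooth bump $\phi$ of integral one, and put $\phi_{x,\rho}=\phi((\cdot-x)/\rho)$. By Lebesgue differentiation, there are $\rho_1>0$ and a set $F\subset B_0$ of positive measure such that $|\int u\phi_{x,\rho}|\ge c\rho^d$ for $x\in F$ and $\rho\le\rho_1$. For such $x$ and small $\rho$,
$$c\rho^d|\psi(x)|-C\rho^{d+1}\le\Big|\int u\psi\phi_{x,\rho}\Big|\le Cs\rho^{d/2-1}.$$
Taking $\rho$ to be a small multiple of $|\psi(x)|$ gives $\sup_F|\psi|\le Cs^{2/(d+4)}$.

Shrink $F$ so that it lies in a ball $B(x_0,\rho_0)$ of small fixed radius. On $B(x_0,2\rho_0)$ there is a solution of $A\varphi=0$ with $\frac12\le\varphi\le2$ and $|\nabla\varphi|\le C$. Then $\operatorname{div}(\varphi^2\nabla(\psi/\varphi))=0$, so the first quoted result gives $\|\psi\|_{B(x_0,\rho_0)}\le Cs^\alpha$.

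Apply the second result with $\Theta=\Lambda_{2r}(0)\setminus B(x_0,\rho_0)$:
$$\exp\Big(-C\log r\,\big(r^{4/3}+\log(1/\|\psi\|_\Theta)\big)\Big)\le Cs^{2\alpha}.$$
Rearrange and add the contribution of the small ball. ∎

## 4. An anti-concentration lemma

**Lemma 4.1.** *Let $p\ne0$ be a real polynomial of degree at most $n$ on $\mathbb R^D$, with $D\le n^2$ and zero set $\mathcal Z$. Let $\Xi=g_0+\sum_k\xi_k$ be a finite sum of independent centred vectors, with $\operatorname{Cov}\Xi=1$. Suppose $g_0$ is Gaussian, and each $\xi_k$ is uniform on three points, counted with multiplicity. If $0<h\le1$ and $\operatorname{Cov}\xi_k\le h^8$ for all $k$, then*
$$\mathbb P(\operatorname{dist}(\Xi,\mathcal Z)\le h)\le Cn^7h.$$

*Proof.* We first show that for a standard Gaussian vector $g$ and any $\epsilon>0$,
$$\mathbb P(\operatorname{dist}(g,\mathcal Z)\le\epsilon)\le4n^3D^{3/2}\epsilon.\tag{4.1}$$
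We compare successive derivatives, as in [Ka].

Let $p_j(x)$ be the Euclidean norm of the tensor $\nabla^jp(x)$. Suppose $p(x)\ne0$ and $p_{j+1}(x)\le p_j(x)/(2\epsilon)$ for all $j<n$. For $y$ within distance $\epsilon$ of $x$, Taylor's formula gives $|p(y)-p(x)|\le(e^{1/2}-1)|p(x)|$, so $p(y)\neq0$. Thus, up to a null set, the event in (4.1) implies
$$|\partial_iF(g)|>\lambda|F(g)|,\qquad F=\nabla^jp,\quad\lambda=(2\epsilon\sqrt D)^{-1},$$
for some $j<n$ and $i\le D$.

Let $f=\langle z,F\rangle$, with $z$ an independent standard Gaussian tensor. At a point where $|\partial_iF|>\lambda|F|$, the Gaussian variables $\partial_if\pm\lambda f$ are positively correlated. So $|\partial_if|>\lambda|f|$ there with probability at least $\frac12$.

On a line in direction $i$, this last inequality holds only within distance $n/\lambda$ of a complex root of $f$. That is a set of length at most $2n^2/\lambda$. Fubini's theorem and a sum over $i,j$ give (4.1).

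Now put $\phi(x)=\mathbb P(\operatorname{dist}(x+hg,\mathcal Z)\le3\sqrt Dh)$. Then $\phi\ge\frac34$ within distance $h$ of $\mathcal Z$, and the third directional derivatives of $\phi$ are bounded by $Ch^{-3}$.

We have $|\xi_k|^2\le3h^8$ and $\sum_k\mathbb E|\xi_k|^2\le D$. Hence $\sum_k\mathbb E|\xi_k|^3\le CDh^4$, and the same bound holds for Gaussian vectors with the same covariances. Lindeberg's replacement argument gives $\mathbb E\phi(\Xi)\le\mathbb E\phi(g)+CDh$. Finally, (4.1) for a rescaling of $p$ gives $\mathbb E\phi(g)\le12n^3D^2h$. ∎

## 5. The induction on scales

Fix $\gamma=10^4d$ and $p=\gamma d+1$. Let $L_0$ be a large integer. The constants $c,C$ do not depend on $L_0$. Put
$$R=\lceil(\log L_0)^{2/3}\rceil,\qquad\delta=\tfrac12\eta^2e^{-C_0R}=L_0^{-o(1)},\qquad m(\ell)=L_0^{-1/10}(1+\ell^{-1/10}).$$
Note that $m(\ell)\ell\ge\ell^{9/10}$ for $\ell\ge L_0$.

A site $y$ is **$(E,\ell)$-regular** if, for all $\psi\in H^2_{\rm loc}$,
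$$\|\chi_y\psi\|\le e^{\ell^{2/3}}\|(H-E)\psi\|_{\Lambda_\ell(y)}+e^{-m(\ell)\ell}\|\psi\|_{\Lambda_\ell(y)}.\tag{5.1}$$
This is a closed condition that depends only on the potential in $\Lambda_\ell(y)$. It therefore also makes sense on a large torus.

**Lemma 5.1.** *If $\ell\ge L_0$ and all tiles meeting $\Lambda_\ell(y)$ are soft, then $y$ is $(E,\ell)$-regular for all $|E|\le\delta$.*

*Proof.* Let $\beta=\sqrt\delta/2$ and $F=\zeta e^{-\beta|\cdot-y|}$. Here $\zeta$ is a cutoff supported in $\Lambda_\ell(y)$ and equal to one on $\Lambda_{\ell-1}(y)$. By Proposition 2.1,
$$\delta\|F\psi\|^2\le\langle F\psi,(H-E)F\psi\rangle=\operatorname{Re}\langle F^2\psi,(H-E)\psi\rangle+\|\psi\nabla F\|^2 .$$
Since $|\nabla F|^2\le\frac\delta2F^2+Ce^{-2\beta\ell}1_{\Lambda_\ell(y)}$, we obtain
$$\|\chi_y\psi\|\le C\delta^{-1}\big(\|(H-E)\psi\|_{\Lambda_\ell(y)}+e^{-\beta\ell}\|\psi\|_{\Lambda_\ell(y)}\big).$$
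This implies (5.1), because $\delta=L_0^{-o(1)}$. ∎

We prove by induction on the integer $L\ge L_0$ that
$$\mathbb P(0\text{ is not }(E,L)\text{-regular})\le L^{-p}\qquad\text{for all }|E|\le\delta.\tag{$R_L$}$$
For $L\le L_0^{2\gamma}$ this follows from Lemma 5.1 and (2.1), since $R^d\ge(\log L_0)^{4/3}$. So let $L>L_0^{2\gamma}$, assume the statement at all smaller scales, and put
$$\ell=\lfloor L^{1/\gamma}\rfloor\ge L_0^2 .$$

Call a set of sites of $\mathbb T$ *sparse* if it is covered by at most $\ell^2$ cubes $\Lambda_{3\ell}(y)$. A set that is not sparse contains $\ell^2$ sites at mutual distances greater than $3\ell$. By independence,
$$\mathbb P\big(\text{the non-}(E,\ell)\text{-regular sites of }\mathbb T\text{ are not sparse}\big)\le\big((4L)^d\ell^{-p}\big)^{\ell^2}\le2^{-\ell^2}.\tag{5.2}$$

The main step is the following proposition, proved in Sections 6 and 7.

**Proposition 5.2.** *Under the induction hypothesis, $\mathbb P(\operatorname{dist}(E,\sigma(H_\omega^L))\le2e^{-\sqrt L})\le\pi(L)$ for all $|E|\le\delta$.*

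**Lemma 5.3.** *Suppose that (5.1), with its last term doubled, holds for all sites of $\mathbb T$ outside a sparse set. Suppose also that $\operatorname{dist}(E,\sigma(H^L_\omega))\ge e^{-\sqrt L}$. Then $0$ is $(E,L)$-regular.*

*Proof.* Put $F=\|(H-E)\psi\|_{\Lambda_L(0)}$ and $b(r)=\max_{|y|\le r}\|\chi_y\psi\|$. Let $\beta=m(\ell)-C\ell^{-1}\log\ell$. Each non-exceptional $y$ with $|y|\le L-\ell$ satisfies
$$\|\chi_y\psi\|\le e^{\ell^{2/3}}F+e^{-\beta\ell}\max_{|z-y|\le\ell}\|\chi_z\psi\|.\tag{5.3}$$
There are at most $\ell^2+1$ disjoint integer intervals $[r_1,r_2]\subset[0,L]$, of total length at least $L-8\ell^3$, that contain $|y|$ for no exceptional $y$.

Let $s=\lceil L^{3/5}\rceil$, and consider such an interval of length $w\ge3s$. Start at any $y$ with $r_1+s\le|y|\le r_1+s+2$. Iterate (5.3) for as long as the current site $z$ satisfies $r_1\le|z|\le r_2-\ell$. This gives
$$\|\chi_y\psi\|\le2e^{\ell^{2/3}}F+e^{-\beta s}b(r_1)+e^{-\beta(w-2s)}b(r_2).\tag{5.4}$$

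Cut $\psi$ off between $\Lambda_{r_1+s}(0)$ and $\Lambda_{r_1+s+1}(0)$, and regard the result as a function on $\mathbb T$. The resolvent bound and (1.1) show that $b(r_1)$ is at most $CL^de^{\sqrt L}$ times the right side of (5.4). Since $\beta s\ge L^{0.55}$, we can absorb the term containing $b(r_1)$:
$$b(r_1)\le e^{2\sqrt L}F+e^{-\beta(w-3s)}b(r_2).$$
As $b$ is nondecreasing, chaining these inequalities gives
$$b(0)\le(\ell^2+1)e^{2\sqrt L}F+e^{-\beta L(1-L^{-1/3})}b(L).$$
Finally, $(\ell^2+1)e^{2\sqrt L}\le e^{L^{2/3}}$ and $\beta(1-L^{-1/3})\ge m(L)$. ∎

By (5.2), Proposition 5.2 and Lemma 5.3, the probability in $(R_L)$ is at most $\pi(L)+2^{-\ell^2}\le L^{-p}$. This closes the induction.

### Proof of Theorem 1.1

Take $I=[0,\delta/2]$. The constant in $\pi$ may decrease finitely many times below. Part (a) is Proposition 5.2.

We next show that for large $L$ and $|x-y|\ge5L$,
$$\mathbb P\big(\exists E\in I:\ \text{neither }x\text{ nor }y\text{ is }(E,L)\text{-regular}\big)\le\pi(L).\tag{5.5}$$
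The torus operators centred at $x$ and $y$ are independent. Apply (5.2) to both, at every point of an $e^{-2\ell}$-net in $I$. Changing $E$ by at most $e^{-2\ell}$ at most doubles the last term in (5.1). So, with probability at least $1-Ce^{2\ell}2^{-\ell^2}$, the first hypothesis of Lemma 5.3 holds on both tori for all $E\in I$.

The first torus has at most $CL^d$ eigenvalues in $[-\delta,\delta]$. Apply Proposition 5.2 to the second torus at each of them. With probability at least $1-CL^d\pi(L)$, no $E\in I$ is within $e^{-\sqrt L}$ of both spectra. Lemma 5.3 now gives (5.5).

**(b)** We argue as in [DK]. Put $L=\lfloor|x-y|/5\rfloor$. By Borel–Cantelli, almost surely, for each $x$ the event in (5.5) occurs for only finitely many $y$.

Let $\psi\neq0$ be a polynomially bounded solution of $H\psi=E\psi$ with $E\in I$. Choose $x$ with $\chi_x\psi\ne0$. By (5.1), $x$ is not $(E,L)$-regular for any large $L$. So every distant $y$ is regular at its scale, and (5.1) shows that $\|\chi_y\psi\|$ decays exponentially. Spectrally almost every energy admits such a solution [Si], which proves (b).

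**(c)** Let $(\varphi_j)$ be an orthonormal eigenbasis of the range of $1_I(H)$. The supremum in (c) is at most $\sum_j\|\chi_x\varphi_j\|\|\chi_y\varphi_j\|$, which is bounded by (1.2). Off the event in (5.5), its $j$-th term is at most
$$e^{-L^{9/10}}\big(\|\varphi_j\|_{\Lambda_L(x)}\|\chi_y\varphi_j\|+\|\chi_x\varphi_j\|\|\varphi_j\|_{\Lambda_L(y)}\big).$$
By Cauchy–Schwarz and (1.2), the sum is then at most $CL^{d/2}e^{-L^{9/10}}$. Take expectations.

**(d)** Let $L=\lfloor|\log\varepsilon|\rfloor$ and $P=1_{[E-\varepsilon,E+\varepsilon]}(H)$. If $0$ is $(E,L)$-regular, square (5.1) and sum over an orthonormal basis of the range of $P$:
$$\operatorname{Tr}\chi_0P\chi_0\le CL^d\big(e^{2L^{2/3}}\varepsilon^2+e^{-2L^{9/10}}\big).$$
The complementary event has probability at most $\pi(L)$, and there we use (1.2). ∎

## 6. Reduction to a small matrix

Fix $|E|\le\delta$, write $A=H^L-E$, and put
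$$K=e^{2\ell^{2/3}},\qquad\theta=e^{-\ell^{4/5}},\qquad\nu=e^{-\ell^{3/4}}.$$
For any fixed $C$ and large $L_0$, we have $L^C\le K$, $K^C\nu\le1$ and $K^C\theta\le\nu$.

### Free sites

Let $\mathbb G=(10\ell\mathbb Z)^d\cap[0,4L-10\ell]^d$, regarded as a subset of $\mathbb T$. For $k\in\mathbb G$, write $\omega_k=s_{k,i_k}$. Here $s_{k,1},s_{k,2},s_{k,3}$ have law $\mu$, the index $i_k$ is uniform on $\{1,2,3\}$, and all these variables are independent.

Call $k\in\mathbb G$ *free* if the following three conditions hold.

1. The triple $(s_{k,i})_i$ is separated.
2. In the tiling translated by $k$, all tiles meeting $\Lambda_{10L_0}(k)$ are soft, whatever the value of $\omega_k$.
3. Every $y$ with $2L_0<|y-k|\le\ell/2$ is $(E,\lfloor|y-k|/2\rfloor)$-regular.

These conditions involve only the triple at $k$ and the $\omega_j$ with $0<|j-k|\le\ell$. They are therefore independent for different $k$, and independent of all the indices.

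Condition 2 fails with probability $o(1)$ as $L_0\to\infty$. By the induction hypothesis, condition 3 fails with probability at most $C\sum_{j\ge L_0}j^{d-1-p}=o(1)$. So each $k\in\mathbb G$ is free with probability at least $c$. Outside an event of probability at most $CL^de^{-c\ell^2}$, every cube $\Lambda_{\ell^2}(y)$ contains a free site. We assume this from now on.

**Lemma 6.1.** *If $k$ is free, then for every value in $J$ of the coupling at $k$ and every $\psi\in H^2(\mathbb T)$,*
$$\|\psi\|_{H^1(B_k^+)}\le e^{2L_0^{5/6}}\big(\|A\psi\|_{\Lambda_\ell(k)}+\theta^2\|\psi\|_{\Lambda_\ell(k)}\big).\tag{6.1}$$

*Proof.* Take $k=0$ and let $W(y)=\exp((|y|+L_0)^{5/6})$. Let $y$ maximize $\|\chi_y\psi\|/W(y)$ over $|y|\le\ell$, and call the maximum $h$.

If $|y|>\ell/2$, then $h\le\theta^2\|\psi\|_{\Lambda_\ell(0)}$. Otherwise $y$ is regular at the scale $\lambda=\max(L_0,\lfloor|y|/2\rfloor)$, by condition 3 or by condition 2 and Lemma 5.1. Hence
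$$hW(y)\le e^{\lambda^{2/3}}\|A\psi\|_{\Lambda_\ell(0)}+(2\lambda+1)^{d/2}e^{\lambda^{5/6}-\lambda^{9/10}}hW(y),$$
so $h\le2\|A\psi\|_{\Lambda_\ell(0)}$. In either case (1.1) finishes the proof. ∎

The prefactor in (6.1) is at most $K^{1/4}$, because $\ell\ge L_0^2$.

Let $S_0$ be the set of free sites. Condition on all triples and all couplings off $S_0$. By (5.2), it suffices to treat conditionings for which the non-regular sites are sparse for at least one $t^0\in J^{S_0}$. Fix such a $t^0$, and let $Z$ be the union of the covering cubes.

Each cube $\Lambda_\ell(y)$ meets at most one $B_k$ with $k\in S_0$. Apply (5.1) for $t^0$, and use (6.1) for $t$ to bound $(A(t^0)-A(t))\psi$. For **every** $t\in J^{S_0}$ and every site $y\notin Z$, we get
$$\|\chi_y\psi\|\le K\|A(t)\psi\|_{\Lambda_{3\ell}(y)}+\theta\|\psi\|_{\Lambda_{3\ell}(y)}.\tag{6.2}$$

Let $S=\{k\in S_0:\Lambda_\ell(k)\cap Z=\emptyset\}$, and condition also on the couplings in $S_0\setminus S$. Configurations are now elements of $J^S$. The remaining random variables $\omega_k$, $k\in S$, are independent and uniform on their triples.

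A cube $\Lambda_{\ell^4}(y)$ contains at least $c\ell^4$ disjoint cubes of radius $2\ell^2$, and at most $C\ell^2$ of these meet $Z$. Therefore
$$\text{every cube }\Lambda_{\ell^4}(y)\text{ meets }S.\tag{6.3}$$

### A finite-rank correction

Let $t^1=(a,\dots,a)$, and let $\Pi$ be the spectral projection of $A(t^1)$ on $[-K^{-2},K^{-2}]$. Squaring and summing (6.2) gives $\|1_{\mathbb T\setminus Z}\Pi\|\le1/10$. By (1.2),
$$n:=\operatorname{rank}\Pi\le2\operatorname{Tr}1_Z\Pi1_Z\le\ell^{d+3}\le L^{1/4000}.$$

Let $\iota$ be an isometry from $\mathbb C^n$ onto the range of $\Pi$ that maps real vectors to real functions. Put $\Phi=\sqrt2K^{-1}1_Z\iota$. The operator $A(t^1)+2K^{-2}\Pi$ has no spectrum in $(-K^{-2},K^{-2})$, and $\|\Phi\Phi^*-2K^{-2}\Pi\|\le K^{-2}/2$. So
$$\|(A(t^1)+\Phi\Phi^*)^{-1}\|\le2K^2.$$

Now let $t\in J^S$ and $(A(t)+\Phi\Phi^*)\psi=f$. Then $A(t)\psi=f$ on each of the disjoint cubes $\Lambda_\ell(k)$, $k\in S$. By (6.1), $\|(A(t)-A(t^1))\psi\|\le K\|f\|+\theta\|\psi\|$. It follows that
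$$G(t)=(A(t)+\Phi\Phi^*)^{-1}$$
exists for all $t\in J^S$. Its norm is at most $CK^3$, also as a map from $L^2$ to $H^2$. If $n=0$, Proposition 5.2 needs no further argument, so assume $n\ge1$.

**Lemma 6.2.** *Let $t\in J^S$, let $k\ne l$ be in $S$, and let $f\in L^2(B_k)$, $g\in L^2(B_l)$. Then*
$$|\langle f,G(t)g\rangle|\le\nu^2\|f\|_{-1}\|g\|_{-1},\qquad c\|f\|_{-1}^2\le\langle f,G(t)f\rangle\le\ell\|f\|_{-1}^2.$$

*Proof.* We have $|\langle f,\psi\rangle|\le C\|f\|_{-1}\|\psi\|_{H^1(B_k^+)}$. By duality, $\|Gg\|\le CK^3\|g\|_{-1}$. Since $AGg=0$ on $\Lambda_\ell(k)$, the first bound follows from (6.1).

For the second bound, keep the couplings on the tiles of condition 2, and extend them to $\mathbb Z^d$ by values in $J_\eta$. Call the resulting operator $\widetilde H$. All its tiles are soft, so $\widetilde H-E\ge\delta$, and therefore
$$c\delta(1-\Delta)\le\widetilde H-E\le C(1-\Delta).$$
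Thus $\varphi=(\widetilde H-E)^{-1}f$ satisfies
$$c\|f\|^2_{-1}\le\langle f,\varphi\rangle\le C\delta^{-1}\|f\|_{-1}^2,\qquad\|\varphi\|\le C\delta^{-1}\|f\|_{-1}.$$
By Lemma 5.1, $\|\chi_y\varphi\|\le e^{-L_0^{9/10}}\|\varphi\|$ for $|y-k|\ge2L_0$.

Let $\zeta$ be a cutoff between $\Lambda_{3L_0}(k)$ and $\Lambda_{3L_0+1}(k)$, and put $\psi=Gf-\zeta\varphi$. On $\Lambda_\ell(k)$ we have $A\psi=[\Delta,\zeta]\varphi$. By (1.1), this has norm at most $e^{-L_0^{9/10}/2}\|f\|_{-1}$. Also $\|\psi\|\le CK^3\|f\|_{-1}$. So (6.1) gives $|\langle f,\psi\rangle|\le o(1)\|f\|_{-1}^2$ as $L_0\to\infty$, which proves the claim. ∎

Define
$$\Psi(t)=K^{-4}G(t)\Phi,\qquad M(t)=K^{-8}\big(1-\Phi^*G(t)\Phi\big).$$
The matrix $M(t)$ is real, symmetric and of size $n\times n$. With $W=\sum_k(t_k'-t_k)u_k$, the resolvent identity gives
$$M(t')-M(t)=\Psi(t')^*W\Psi(t),\qquad\Psi(t')-\Psi(t)=-G(t')W\Psi(t).\tag{6.4}$$
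Direct computation gives
$$A\Psi=K^4\Phi M,\qquad1=K^8M+K^4\Phi^*\Psi,\qquad A^{-1}=G+\Psi M^{-1}\Psi^*,\tag{6.5}$$
where the last identity holds whenever $M$ is invertible.

For $k\in S$ and $U\subset S$, define real nonnegative matrices by
$$\langle v,P_k(t)v\rangle=\|u_k\Psi(t)v\|_{-1}^2,\qquad Q_U(t)=\sum_{k\in U}P_k(t).$$
Our normalization ensures $\|\Psi\|\le1$ and $\|M\|+\|Q_S\|\le1$. Let $X_k^t(s)$ be the change in $M(t)$ when $t_k$ is replaced by $s$.

**Lemma 6.3.** *Let $t,t'\in J^S$ agree off $U$.*

**(i)** *$Q_U(t')\le\ell^3Q_U(t)$. If $t$ and $t'$ differ only at $l\in U$, then $Q_{U\setminus\{l\}}(t')\le(1+\nu)Q_U(t)$.*

**(ii)** *$\pm\big(M(t')-M(t)-\sum_{k\in U}X_k^t(t_k')\big)\le\nu Q_U(t)$.*

**(iii)** *For each $k\in S$ there are real numbers $c_{k,i}$ with $\sum_ic_{k,i}=0$ and $|c_{k,i}|\le\ell^4$ such that*
$$\sum_{i=1}^3c_{k,i}X_k^t(s_{k,i})\ge P_k(t).$$

*Proof.* Fix $v$ and put $a_k(t)=\|u_k\Psi(t)v\|_{-1}$. By (6.4) and Lemma 6.2, using Cauchy–Schwarz for the positive form $G$ on $L^2(B_k)$,
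$$a_k(t')\le(1+C\ell|t_k'-t_k|)\,a_k(t)+C\nu^2\sum_{l\in U}a_l(t).$$
Since $|S|\le(4L)^d$, squaring and summing gives (i).

By (6.4),
$$\partial_kM=\Psi^*u_k\Psi,\qquad\partial_k\partial_lM=-\Psi^*(u_kGu_l+u_lGu_k)\Psi.$$
Let $k\ne l$ be in $U$. Lemma 6.2 and (i) give $\pm\partial_k\partial_lM\le\nu^2\ell^3Q_U(t)$ at every configuration that agrees with $t$ off $U$. The difference in (ii) is a sum of at most $|U|^2$ integrals of such mixed derivatives over rectangles in $J^2$. This proves (ii).

For (iii), vary only the $k$-th coordinate. In Case A, Lemma 6.2 and (i) with $U=\{k\}$ give $-\partial_k^2M\ge c\ell^{-3}P_k(t)$ along the whole segment. Take a suitable multiple of the second divided difference at the separated triple.

In Case B, $\int u_k|\psi|^2\ge c\|u_k\psi\|_{-1}^2$. Hence $\partial_kM\ge c\ell^{-3}P_k(t)$ along the segment, and we take a multiple of $X^t_k(b)-X^t_k(a)$. ∎

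## 7. Proof of Proposition 5.2

We track the regularized determinant
$$\mathcal D(t,U)=|\det(M(t)+iQ_U(t))|\le1 .$$
Note that $\mathcal D(t,\emptyset)=|\det M(t)|$.

### The determinant can only decrease gradually

**Lemma 7.1.** *Let $U',U''\subset U\subset S$, and let $t',t''$ agree off $U$. Suppose every site of $U$ is within distance $r$ of $U'$, where $\ell\le r\le L^{1/4}$. If $X\ge nr^{4/3}$, then*
$$\mathcal D(t'',U'')\ge e^{-X}\quad\Longrightarrow\quad\mathcal D(t',U')\ge e^{-X\log^2L}.$$
*Moreover, $\mathcal D(t,S)\ge e^{-L^{1/3}}$ for every $t$.*

*Proof.* Let $v\in\mathbb C^n$ be a unit vector with $|(M(t')+iQ_{U'}(t'))v|\le s\le1$. Taking the imaginary part of the inner product with $v$ gives $\langle v,Q_{U'}(t')v\rangle\le s$. Hence $|M(t')v|\le2\sqrt s$.

Put $\psi=\Psi(t')v$. By (6.5), $A(t')\psi$ is supported in $Z$, and
$$\|u_k\psi\|_{-1}+\|A(t')\psi\|\le K^4\sqrt s\qquad(k\in U').$$
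Lemma 3.1 gives, with $\kappa=c/\log L$,
$$\|\psi\|_{\Lambda_{2r}(k)}\le K^4e^{2r^{4/3}}s^\kappa\qquad(k\in U').\tag{7.1}$$
These cubes cover $B_U=\bigcup_{k\in U}B_k$. By (6.4) and Lemma 6.3(i),
$$|(M(t'')-M(t'))v|\le C\|\psi\|_{B_U},$$
$$|Q_{U''}(t'')v|^2\le\ell^3\langle v,Q_U(t')v\rangle\le C\ell^3\|\psi\|^2_{B_U}.$$
Therefore $|(M(t'')+iQ_{U''}(t''))v|\le e^{3r^{4/3}}s^\kappa$.

By the min-max principle, the ordered singular values of the two matrices satisfy $s_j''\le e^{3r^{4/3}}(s_j')^\kappa$. Multiplying over $j$ gives
$$\mathcal D(t'',U'')\le e^{3nr^{4/3}}\mathcal D(t',U')^\kappa,$$
which proves the first claim.

For the second claim, take $U'=S$ and $r=\ell^4$. By (6.3), the cubes in (7.1) cover $\mathbb T$. The middle identity in (6.5) gives
$$1\le2K^8\sqrt s+K^4\|\psi\|\le e^{3r^{4/3}}s^\kappa.$$
This bounds every singular value from below, so $\mathcal D(t,S)\ge\exp(-3n\ell^{16/3}/\kappa)\ge e^{-L^{1/3}}$. ∎

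### One round of anti-concentration

**Lemma 7.2.** *Let $U\subset S$, condition on the couplings off $U$, and let $L^{1/3}\le X\le L$. With probability at least $1-L^{-1/400}$, there is $U'\subset U$ with $|U\setminus U'|\le L^{1/15}X$ and*
$$|\det M(\omega)|\ge L^{-(d+3)n}\,\mathcal D(\omega,U')-L^2e^{-X}.\tag{7.2}$$

*Proof.* Put
$$h=L^{-1/160},\qquad\tau=h^8=L^{-1/20},\qquad\rho=L^{-d-3},\qquad\varepsilon=e^{-X}.$$
We work in the space of real symmetric $n\times n$ matrices with the Hilbert–Schmidt inner product. Its dimension is $D\le n^2$.

*Step 1: revealing the dominant sites.* We reveal couplings one at a time. At each stage, let $V\subset U$ be the unrevealed set. Let $t$ equal $\omega$ off $V$ and $a$ on $V$, and write $Q=Q_V(t)$. Define quadratic forms by
$$\Gamma_k[Y]=\operatorname{Var}_{\omega_k}\operatorname{Tr}\big(YX_k^t(\omega_k)\big),$$
$$\Gamma[Y]=\sum_{k\in V}\Gamma_k[Y]+\rho^2\operatorname{Tr}(YQYQ)+\varepsilon^2\operatorname{Tr}Y^2 .$$
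Then $\varepsilon^2\le\Gamma\le L^{d+1}$. If $\Gamma_k\le\tau\Gamma$ for all $k\in V$, we stop. Otherwise we reveal the first site $l$, in a fixed order, at which this fails.

Let primes denote the next stage. Lemma 6.3(ii) for the set $\{k,l\}$ gives $\pm(X_k^{t'}(s)-X_k^t(s))\le\nu Q$ for $k\in V\setminus\{l\}$. Hence
$$\big|\operatorname{Tr}Y(X_k^{t'}(s)-X_k^t(s))\big|\le\nu\|Q^{1/2}YQ^{1/2}\|_1\le\nu\sqrt n\,\rho^{-1}\Gamma[Y]^{1/2}.$$
So $\Gamma_k'[Y]^{1/2}\le\Gamma_k[Y]^{1/2}+\nu\sqrt n\rho^{-1}\Gamma[Y]^{1/2}$. Also $Q'\le(1+\nu)Q$ by Lemma 6.3(i). Together these give
$$\Gamma'\le(1+\sqrt\nu)\Gamma-\Gamma_l .$$

The form $\Gamma_l$ has an eigenvalue greater than $\tau$ relative to $\Gamma$. Thus
$$\det\Gamma'\le(1+\sqrt\nu)^{D-1}(1+\sqrt\nu-\tau)\det\Gamma\le e^{-\tau/2}\det\Gamma .$$
The procedure therefore stops after at most $2\tau^{-1}D\log(L^{d+1}\varepsilon^{-2})\le L^{1/15}X$ steps.

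Let $U'=V$ be the final unrevealed set, and condition on everything revealed. Each choice depended only on values already revealed. So the $\omega_k$, $k\in V$, are still independent and uniform on their triples.

*Step 2: the remaining sum.* Let $g_1,g_2$ be independent standard Gaussian symmetric matrices, and put
$$\Xi=M(t)+\sum_{k\in V}X_k^t(\omega_k)+\rho Q^{1/2}g_1Q^{1/2}+\varepsilon g_2 .$$
The covariance form of $\Xi$ is $\Gamma$. So $\Xi$ has identity covariance for the Euclidean norm
$$\|B\|_*=\sup\{\operatorname{Tr}YB:\Gamma[Y]\le1\}.$$
Apply Lemma 4.1 to the polynomial $\det(\mathbb E\Xi+\cdot)$. With probability at least $1-Cn^7h-2n^2L^{-2}\ge1-L^{-1/400}$, both of the following hold:

- $\Xi+B$ is invertible whenever $\|B\|_*\le h$;
- $\|g_1\|\le L$ and $\|g_2\|\le L$.

We work on this event.

Let $W=\sum_{k\in V}\sum_ic_{k,i}X_k^t(s_{k,i})$. By Lemma 6.3(iii), $W\ge Q\ge0$. Since $\sum_ic_{k,i}=0$,
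$$|\operatorname{Tr}YW|\le3\ell^4\sum_{k\in V}\Gamma_k[Y]^{1/2}\le3\ell^4|S|^{1/2}\Gamma[Y]^{1/2}.$$
Thus $\|W\|_*\le hL^{d+1}$, and $\Xi+\sigma W$ is invertible for all real $|\sigma|\le L^{-d-1}$. In particular, the two matrices $\Xi\pm L^{-d-1}W$ have the same signature. By monotonicity of eigenvalues, every symmetric matrix between them is invertible.

Put $\widetilde M=M(\omega)+\varepsilon g_2$ and $\widetilde Q=Q_V(\omega)$. For real $|\sigma|\le L^{-d-2}$, Lemma 6.3(i) and (ii) give
$$\pm(\widetilde M+\sigma\widetilde Q-\Xi)\le(\nu+\rho L+|\sigma|\ell^3)Q\le L^{-d-1}W .$$
So $\widetilde M+\sigma\widetilde Q$ is invertible for all these $\sigma$. It follows that the symmetric matrix $\widetilde Q^{1/2}\widetilde M^{-1}\widetilde Q^{1/2}$ has norm at most $L^{d+2}$. Hence
$$|\det(\widetilde M+i\widetilde Q)|\le L^{(d+3)n}|\det\widetilde M| .$$
Removing the term $\varepsilon g_2$ changes each determinant by at most $3nL\varepsilon$. This gives (7.2). Since (7.2) does not involve $g_1$ or $g_2$, the probability bound holds for $\omega$ alone. ∎

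### The sweep

Let $w=\lfloor L^{4/5}\rfloor$. The projection of $Z$ on the first coordinate consists of at most $\ell^2$ arcs of length at most $7\ell$. After shifting that coordinate, we may assume that $Z$ misses the slab $-3w\le x_1\le3w$.

Represent first coordinates in $[0,4L)$, and put
$$U_j=\{k\in S:k_1\ge j\},\qquad0\le j\le j_*=4L-w .$$
Let $\omega^j$ equal $\omega$ off $U_j$ and $a$ on $U_j$. The quantity $\mathcal D_j=\mathcal D(\omega^j,U_j)$ is measurable with respect to the $\sigma$-algebra $\mathcal F_j$ generated by the couplings off $U_j$.

Define levels
$$X_i=L^{1/3}(\log L)^{5i},\qquad0\le i\le i_*=\Big\lfloor\frac{\log L}{75\log\log L}\Big\rfloor,$$
so that $X_{i_*}\le L^{2/5}$. Let $T_i$ be the first $j\le j_*$ with $\mathcal D_j<e^{-X_i}$, and let $T_i=\infty$ if there is none. These are stopping times with $T_i\le T_{i+1}$. By the second claim of Lemma 7.1, $T_i\ge1$.

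**Claim.** *For $i<i_*$, on the event $\{T_i=j\}$ we have $\mathbb P(T_{i+1}<\infty\mid\mathcal F_j)\le L^{-1/400}$.*

*Proof of the claim.* Apply Lemma 7.2 with $U=U_j$ and $X=X_i\log^3L$. We show that its conclusion forces $T_{i+1}=\infty$.

Let $r=\lceil L^{1/25}X_i^{1/2}\rceil$. Then $\ell\le r\le L^{1/4}$ and $nr^{4/3}\le X_i$. The slab defining $U_j$ has width at least $w>r$. By (6.3) and $d\ge2$, each site of $U_{j-1}$ has at least
$$c(r/\ell^4)^d>L^{1/15}X$$
sites of $U_j$ within distance $r$. At least one of them lies in $U'$.

We have $\mathcal D_{j-1}\ge e^{-X_i}$, and $\omega^{j-1}$ agrees with $\omega$ off $U_{j-1}$. So Lemma 7.1 gives $\mathcal D(\omega,U')\ge e^{-X_i\log^2L}$. By (7.2),
$$\mathcal D(\omega,\emptyset)=|\det M(\omega)|\ge e^{-2X_i\log^2L}.$$

Now fix any $j'\le j_*$. Apply Lemma 7.1 with $(t'',U'')=(\omega,\emptyset)$, $(t',U')=(\omega^{j'},U_{j'})$, $U=U_{j'}$ and $r=\ell$. This gives
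$$\mathcal D_{j'}\ge e^{-2X_i\log^4L}\ge e^{-X_{i+1}}.$$
Hence $T_{i+1}=\infty$. ∎

Iterating the claim gives $\mathbb P(T_{i_*}<\infty)\le L^{-i_*/400}$.

Suppose $T_{i_*}=\infty$. Then $\mathcal D_{j_*}\ge e^{-L^{2/5}}$, so Lemma 7.1 gives
$$\mathcal D(\omega,U_{j_*})\ge\exp(-L^{2/5}\log^2L).$$
The set $U_{j_*}$ is at distance at least $2w$ from $Z$, and $A\Psi v=0$ off $Z$. Iterating (6.2) $\lfloor w/(3\ell)\rfloor$ times gives $\|Q_{U_{j_*}}(\omega)\|\le e^{-L^{3/4}}$. Therefore $|\det M(\omega)|\ge e^{-L^{0.45}}$.

Since $\|M\|\le1$, this implies $\|M(\omega)^{-1}\|\le e^{L^{0.45}}$. By (6.5),
$$\|(H_\omega^L-E)^{-1}\|\le CK^3+e^{L^{0.45}}<\tfrac12e^{\sqrt L}.$$

The bound on the conditional probability is uniform over the conditionings of Section 6. Adding the two exceptional events from that section, we obtain
$$\mathbb P\big(\operatorname{dist}(E,\sigma(H^L_\omega))\le2e^{-\sqrt L}\big)\le2^{-\ell^2}+CL^de^{-c\ell^2}+L^{-i_*/400}\le\pi(L).$$
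This proves Proposition 5.2 and completes the proof of Theorem 1.1. ∎
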